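\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Quasimodularity in Chow Groups of Special Cycles with Coefficients
Arising from Even Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Let $M$ be an even lattice of signature $(n,2)$, and let $X$ be an associated
orthogonal modular variety. The Weil representation $\rho_{M}$ governs the
rational equivalences among the special cycles on $X$. Extending \cite{GKZ},
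Borcherds \cite{B} proved that the classes of the special divisors are the
coefficients of a modular form with representation $\rho_{M}$. Kudla
conjectured the analogous statement in the Chow group of codimension $r$, for
the Weil representation of $Mp_{2r}(\ZZ)$ (see \cite{K}). This was established
by Zhang \cite{Zh} and by Bruinier and Raum \cite{BR}, and \cite{R} treats the
unitary case. Theorems of this kind are among the applications behind Zemel's
evaluation of $\rho_{M}$ in \cite{Z1}, a paper which ends by suggesting the
passage to larger symplectic groups.

All these results concern trivial coefficients. In order to reach automorphic
forms of higher weight one needs cycles on families of abelian varieties over
$X$, the prototype being the Heegner cycles on Kuga--Sato varieties. In
cohomology the picture is complete: Funke and Millson \cite{FM}, generalizing
\cite{KM}, showed that special cycles with coefficients yield vector-valued
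Siegel modular forms. Much less is known modulo rational equivalence. For $n=1$,
Zemel \cite{Z2} proved modularity modulo certain relations produced by a theta
lift. Recently Du \cite{D} obtained it in the Chow groups of the Kuga--Sato
varieties over $X_{0}(N)$, using the geometry of Kummer surfaces. We know of no
earlier result for general $n$, not even that the cycles span a space of finite
dimension. In the arithmetic theta lifting of general weight which Liu \cite{L}
proposes for unitary groups, the corresponding modularity is a hypothesis.

\smallskip

In this paper we obtain such results for every $n$ and every $M$. A tuple
$x=(x_{1},\ldots,x_{r})$ spanning a positive definite space defines a special
subvariety of $X$. Over it we place a cycle which depends polynomially on $s$
linear combinations of the $x_{i}$. The main example is a product of the
divisors which these vectors define on a power of the Kuga--Satake abelian
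scheme, and a Young diagram with $s$ rows in \cite{FM} requires $s$ vectors. Let
$\Theta$ be the generating series of the resulting Chow classes, and let
$\omega$ be the class of the Hodge bundle. Our main result, Theorem \ref{main},
has two parts.
\begin{itemize}
\item[$(i)$] \emph{If $s<r$ then the coefficients of $\Theta$ span a
finite-dimensional subspace of the Chow group, and $\Theta$ is a Siegel
quasimodular form for the Weil representation.}
\item[$(ii)$] \emph{For every $s \leq r$, hence for all the weights and in all
codimensions, the same is true of $\omega\cdot\Theta$. Moreover, this series
transforms like a theta series with polynomial coefficients.}
\end{itemize}
The degree of the polynomial is arbitrary. The first part includes the
codimension $r=\frac{n+1}{2}$ of arithmetic theta lifting for every odd
$n\geq3$, and it suffices for defining that lifting for the weights in question.
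Quasimodular forms must appear, since the coefficients are not assumed to be
harmonic. We do not remove the factor $\omega$ when $s=r$. In particular our
theorem says nothing for $n=r=1$, and it complements \cite{D} rather than
containing it.

The difficulty is the following. The argument of \cite{Zh} fixes
$x_{1},\ldots,x_{r-1}$ and applies the theorem of Borcherds to the sum over
$x_{r}$. This works only when the coefficient does not involve $x_{r}$. Hence
only some components of each Fourier--Jacobi coefficient are known to be
modular, and the convergence theorems of \cite{BR}, \cite{P1}, and \cite{P2} do
not apply. We show that this partial information nevertheless controls the whole
series, so that no rational equivalences beyond those of Borcherds are needed.

The proof has two steps. First we prove convergence, by an induction on the
index of the Jacobi forms. Inductions of this sort, based on a quantitative
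Sturm bound, were introduced by Pollack in \cite{P1}. In our situation some of
the first coefficients of each Jacobi form are inaccessible, and we replace the
Sturm bound by an uncertainty principle. Once the series converges, its
translates under $Mp_{2r}(\ZZ)$ attach a polynomial to every Lagrangian subspace
of $\QQ^{2r}$, and the partial modularity says that these polynomials agree on
intersections. The second step shows that for $r\geq2$ they all come from a
single polynomial, which is precisely quasimodularity. This is a symplectic
counterpart of Gleason's theorem on Hilbert spaces. Its linear case is
Proposition 2.13 of \cite{EP}, and \cite{AL} contains related results for
distributions on Lie groups.

\smallskip

There are 7 sections. Section \ref{Quasi} introduces the Weil representations
and the quasimodular forms which we use. Section \ref{Cycles} defines the cycles
and proves their partial modularity. Section \ref{Lag} deals with polynomials on
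Lagrangian subspaces. The uncertainty principle is proved in Section
\ref{Uncert}, and convergence in Section \ref{Conv}. Section \ref{Main} contains
the main theorem. Section \ref{KS} applies it to Kuga--Satake varieties and
describes what remains open.

\section{Weil Representations and Quasimodular Forms \label{Quasi}}

This section fixes the notation and proves the two properties of quasimodular
forms which will be needed.

\medskip

Put $\ee(z)=e^{2\pi iz}$, and write $T[\xi]=\xi^{\top}T\xi$ for a symmetric
matrix $T$. Let $\mathcal{H}_{r}$ be the Siegel upper half-space of degree $r$.
An element $\gamma$ of $Mp_{2r}(\ZZ)$ is a matrix $\binom{A\ B}{C\ D} \in
Sp_{2r}(\ZZ)$ together with a holomorphic square root $\varphi(\Omega)$ of
$\det(C\Omega+D)$.

Let $M$ be an even lattice, with $D_{M}=M^{*}/M$ and $V=M_{\QQ}$. We view $x \in
V^{r}$ as a column, and let $Q(x)$ be the matrix with entries
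$\frac{1}{2}(x_{i},x_{j})$. The Weil representation $\rho_{M,r}$ of
$Mp_{2r}(\ZZ)$ on $\CC[D_{M}^{r}]$ is unitary and has finite image (see
\cite{W} and \cite{Zh}). We use only the following facts about it. The element
$\big(\binom{1\ B}{0\ 1},1\big)$ multiplies $e_{\mu}$ by $\ee(\tr Q(\mu)B)$, and
$\big(\diag(A,A^{-\top}),\varphi\big)$ takes $e_{\mu}$ to
$\varphi^{-sgn(M)}e_{A^{-\top}\mu}$. The restriction of $\rho_{M,i+j}$ to
$Mp_{2i}(\ZZ) \times Mp_{2j}(\ZZ)$ is $\rho_{M,i}\otimes\rho_{M,j}$. Finally,
$\rho_{M,1}$ is the representation $\rho_{M}$ of \cite{Z1}.

\medskip

Fix integers $s\geq1$ and $m\geq0$, a positive $k\in\frac{1}{2}\ZZ$, and a
unitary representation $\rho$ of $Mp_{2r}(\ZZ)$, with finite image, on a
finite-dimensional space $E$. Let $\mathcal{P}_{r}$ be the space of polynomials
of degree at most $m$ in the entries of an $s \times r$ matrix $u$. The group
$Mp_{2r}(\ZZ)$ acts from the right on functions $F:\mathcal{H}_{r} \to
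E\otimes\mathcal{P}_{r}$ by
\[(F|\gamma)(\Omega;u)=\varphi(\Omega)^{-2k}\rho(\gamma)^{-1}F(\gamma\Omega;u).\]

Assume that $s \leq r$, and let $\mathcal{J}_{r}$ be the variety of pairs
$(c,d)$ of complex $s \times r$ matrices for which $cd^{\top}$ is symmetric. Its
points are the $s$-tuples of mutually orthogonal row vectors in the symplectic
space $\CC^{2r}$, and it is preserved by the maps $(c,d)\mapsto(c,c\Omega+d)$.
We call $F$ \emph{quasimodular}, of weight $k$ and representation $\rho$, if
\begin{equation}
(F|\gamma)(\Omega;u)=H\big(\Omega;uC,u(C\Omega+D)\big)\quad\text{for all }
\gamma \in Mp_{2r}(\ZZ). \label{qm}
\end{equation}
Here $H(\Omega;c,w)$ is an $E$-valued polynomial function of
$(c,w)\in\mathcal{J}_{r}$, of degree at most $m$, which is holomorphic in
$\Omega$ and has a Fourier expansion $\sum_{T\geq0}H_{T}(c,w)\ee(\tr T\Omega)$.
If $H$ does not depend on $c$ then $F$ is a holomorphic vector-valued Siegel
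modular form. We say that $F$ is of \emph{theta type} if $H$ is a polynomial in
$w$ and $cw^{\top}$. This is the behavior of the series $\sum_{x}P(ux)\ee(\tr
Q(x)\Omega)e_{x}$ attached to a positive definite lattice and an arbitrary
polynomial $P$.

For example, let $r=s=1$ and $F=f(\tau)u^{m}$. Then $F$ is quasimodular when $f$
is a quasimodular form of weight $k+m$ and depth at most $m$ in the usual sense,
and it is of theta type when the depth is at most $\frac{m}{2}$.

\begin{lem}
Eq. \eqref{qm} determines $H$, and implies that
\begin{equation}
H(\gamma\Omega;c,w)=\varphi(\Omega)^{2k}\rho(\gamma)
H\big(\Omega;c(C\Omega+D)^{-\top}+wC,\,w(C\Omega+D)\big). \label{Hlaw}
\end{equation}
For $r\geq2$ the condition on the Fourier expansion of $H$ is automatic. The
space of quasimodular forms with given $r$, $s$, $m$, $k$, and $\rho$ has finite
dimension. \label{findim}
\end{lem}

\begin{proof}
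The group $Sp_{2r}(\ZZ)$ is transitive on the rational Lagrangian subspaces, and
these are Zariski dense among the complex ones. Hence the tuples $(uC,uD)$ are
Zariski dense in $\mathcal{J}_{r}$, and $H$ is unique. Put
$G(\Omega;c,d)=H(\Omega;c,c\Omega+d)$. Applying Eq. \eqref{qm} to products of
two elements gives
$G(\gamma\Omega;v)=\varphi(\Omega)^{2k}\rho(\gamma)G(\Omega;v\gamma)$ for $v$ in
this dense set. This is Eq. \eqref{Hlaw}, because
$A-(\gamma\Omega)C=(C\Omega+D)^{-\top}$.

It follows that $H$ is periodic, and that its Fourier coefficients satisfy
\begin{equation}
H_{hTh^{\top}}(c,w)=\rho_{h}H_{T}(ch^{-\top},wh),\qquad h \in GL_{r}(\ZZ),
\label{Hcoef}
\end{equation}
where $\rho_{h}$ is the unitary operator $\varphi^{-2k}\rho(\gamma)^{-1}$ for
$\gamma$ lying over $\diag(h^{\top},h^{-1})$. The norm of a coefficient thus
changes at most polynomially in $h$, so that the usual proof of the Koecher
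principle applies for $r\geq2$. Finally, by Eq. \eqref{Hlaw} the part of $H$ of
highest degree in $c$ is a holomorphic vector-valued Siegel modular form.
Filtering by this degree proves the last assertion.
\end{proof}

For $F=\sum_{T}F_{T}\ee(\tr T\Omega)$ of degree $r+1$ we define the Siegel
operator by \[(\Phi F)(\Omega;u)=\sum_{T}F_{\diag(T,0)}(u,0)\ee(\tr
T\Omega),\qquad\Omega\in\mathcal{H}_{r},\] where $(u,0)$ is $u$ with a column of
zeros appended.

\begin{lem}
If $s \leq r$ and $F$ is quasimodular of degree $r+1$, then $\Phi F$ is
quasimodular of theta type for the restriction of $\rho$ to $Mp_{2r}(\ZZ)$.
\label{Phi}
\end{lem}

\begin{proof}
Evaluate Eq. \eqref{qm} for $\gamma \in Mp_{2r}(\ZZ)$ at $\diag(\Omega,iy)$ and
$(u,0)$, and let $y\to\infty$. We find that $\Phi F$ is quasimodular, and that
its function $H$ has the Fourier coefficients
$H_{\diag(T,0)}\big((c,0),(w,0)\big)$.

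Fix $T$, and let $h \in GL_{r+1}(\CC)$ act on $\mathcal{J}_{r+1}$ by
$(c,w)\mapsto(ch^{-\top},wh)$. By Eq. \eqref{Hcoef}, $H_{\diag(T,0)}$ is
invariant under $\binom{1_{r}\ b}{0\ \ 1}$ for $b$ in a subgroup of finite index
in $\ZZ^{r}$, hence for all $b\in\CC^{r}$. Let $H^{0}$ be its projection onto
the invariants of the torus $\diag(1_{r},t)$. It takes the same values at the
points $\big((c,0),(w,0)\big)$, which the torus fixes. As the torus normalizes
the unipotent group, $H^{0}$ is invariant under all the matrices
$\binom{1_{r}\ b}{0\ \ t}$.

We now use the transfer principle of invariant theory. For an $(r+1) \times r$
matrix $\Xi$ of rank $r$, put $H^{1}(c,w,\Xi)=H^{0}(ch^{-\top},wh)$, where $h$
is any invertible matrix whose first $r$ columns form $\Xi$. This is a
well-defined regular function. It extends to a polynomial in $\Xi$, since the
matrices of smaller rank have codimension 2. It is invariant under
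$(c,w,\Xi)\mapsto(ch^{-\top},wh,h^{-1}\Xi)$, so that by reductivity it is the
restriction of an invariant polynomial in unconstrained $c$, $w$, and $\Xi$. By
the first fundamental theorem for $GL_{r+1}$ (see \cite{GW}) it is a polynomial
in $w\Xi$ and $cw^{\top}$. Taking $\Xi=\binom{1_{r}}{0}$ proves the lemma.
\end{proof}

\section{Special Cycles with Coefficients \label{Cycles}}

Here we define the generating series and record what the theorem of Borcherds
says about it. All varieties are complex, and all Chow groups are tensored with
$\CC$.

\medskip

Let $M$ have signature $(n,2)$ with $n\geq1$, and let $\mathcal{D}$ be a
component of the space of oriented negative definite planes in $V_{\RR}$. Let
$\Gamma$ be a torsion-free subgroup of finite index in the group of those
automorphisms of $M$ which preserve $\mathcal{D}$ and act trivially on $D_{M}$.
Then $X=\Gamma\backslash\mathcal{D}$ is smooth and quasi-projective. We write
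$\omega$ for the class of the line bundle of modular forms of weight 1 on $X$,
and for all its pull-backs. For a positive definite subspace $U \subseteq V$,
let $\mathcal{D}_{U}$ consist of the planes orthogonal to $U$, and let
$\Gamma_{U}$ be the pointwise stabilizer of $U$. The smooth variety
$X_{U}=\Gamma_{U}\backslash\mathcal{D}_{U}$ has dimension $n-\dim U$ and is
finite over $X$. Let $[X_{U}]$ be the push-forward of its fundamental class.

Our only source of rational equivalences is the following result. It is Theorem
4.5 of \cite{B} combined with \cite{McG} (see also Theorem 1.3 of \cite{YZZ}).
\begin{thm}
The series \[-\omega e_{0}+\sum_{y\in\Gamma \backslash M^{*},\
Q(y)>0}[X_{\QQ y}]\,\ee\big(Q(y)\tau\big)e_{y+M}\] has coefficients in a
finite-dimensional subspace of $CH^{1}(X)$, and is a holomorphic modular form of
weight $1+\frac{n}{2}$ and representation $\rho_{M}$. \label{Bor}
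\end{thm}

Let $Y \to X$ be a smooth morphism of quasi-projective varieties. Put
$Y_{U}=Y\times_{X}X_{U}$, with the finite map $i_{U}:Y_{U} \to Y$. A
\emph{coefficient system in $s$ vectors} on $Y$, of codimension $q$, is a family
of polynomial maps $P_{U}:U^{s} \to CH^{q}(Y_{U})$ of degree at most $m$, one
for each positive definite $U$, with two properties. If $U \subseteq U'$ and $y
\in U^{s}$ then $P_{U'}(y)$ is the pull-back of $P_{U}(y)$. If $g\in\Gamma$ then
the isomorphism $Y_{U} \to Y_{gU}$ takes $P_{U}(y)$ to $P_{gU}(gy)$. Examples
are given in Section \ref{KS}.

Call $x \in V^{r}$ \emph{positive} if its entries span a positive definite space
$U$ (possibly 0). For such $x$ and a rational $s \times r$ matrix $u$ we put
\[Z(x;u)=(-\omega)^{r-\dim U} \cdot i_{U*}P_{U}(ux) \in CH^{r+q}(Y).\] This is a
polynomial in $u$, and it depends only on the $\Gamma$-orbit of $x$. The
positive $x\in(M^{*})^{r}$ with a given $Q(x)$ form finitely many orbits, so
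that we have a formal series
\[\Theta_{P,r}(\Omega;u)=\sum_{x\in\Gamma\backslash(M^{*})^{r},\ x\text{
positive}}Z(x;u)\,\ee\big(\tr Q(x)\Omega\big)e_{x+M^{r}}.\] For $Y=X$ and
$P_{U}=1$ it is the series of Kudla.

\medskip

Consider now any formal series $F=\sum_{T\geq0}F_{T}\ee(\tr T\Omega)$ of degree
$r\geq1$, in which $F_{T} \in E\otimes\mathcal{P}_{r}$ and $T$ runs over
rational matrices with a fixed common denominator. Here $s$ is arbitrary. Write
$T=\binom{N\ \ b}{b^{\top}\ t}$, with $N$ of size $r-1$. We call $F$
\emph{partially modular} if it satisfies the following conditions.
\begin{itemize}
\item[(S)] For $\gamma$ with $C=0$ we have $(F|\gamma)(\Omega;u)=F(\Omega;uD)$
as formal series.
\item[(J)] For every $N$, the sum over those $T$ with upper left block $N$
\[F^{N}(\tau,z;u')=\sum_{b,t}F_{T}(u',0)\ee(t\tau+2b^{\top}z)\] converges
absolutely on $\mathcal{H}_{1}\times\CC^{r-1}$. Moreover, for
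$\gamma=\big(\binom{*\ *}{c\ d},\varphi\big)$ in the copy of $Mp_{2}(\ZZ)$
belonging to the last coordinate we have
\[F^{N}\Big(\gamma\tau,\frac{z}{c\tau+d}\Big)=\varphi(\tau)^{2k}
\ee\Big(\frac{cN[z]}{c\tau+d}\Big)\rho(\gamma)F^{N}(\tau,z).\]
\end{itemize}
Condition (J) involves only those $u$ whose last column vanishes. Condition (S)
gives, with the unitary operators $\rho_{h}$ from above,
\begin{equation}
F_{hTh^{\top}}(u)=\rho_{h}F_{T}(uh),\qquad h \in GL_{r}(\ZZ). \label{sym}
\end{equation}

The next proof is that of \cite{Zh}, with the coefficients carried along.
\begin{prop}
For every linear functional $\psi$ on $CH^{r+q}(Y)$, the series
$\psi(\Theta_{P,r})$ is partially modular, with $k=1+\frac{n}{2}$ and
$\rho=\rho_{M,r}$. \label{partial}
\end{prop}

\begin{proof}
Condition (S) follows from the formulae for $\rho_{M,r}$, the equality
$2k-sgn(M)=4$, and the relation $Z(hx;u)=Z(x;uh)$ for $h \in GL_{r}(\ZZ)$.

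For (J), write $x=(x',y)$ with $x'\in(M^{*})^{r-1}$. There are finitely many
orbits of positive $x'$ with $Q(x')=N$, and we treat the contribution of each of
them separately. Let $U$ be the span of $x'$, so that $y$ runs over
$\Gamma_{U} \backslash M^{*}$. Put $M_{1}=M \cap U$ and $M_{2}=M \cap
U^{\perp}$, and write $y=y_{1}+y_{2}$ with $y_{i} \in M_{i}^{*}$. As $M^{*}$
projects onto $M_{2}^{*}$, the group $\Gamma_{U}$ acts trivially on $D_{M_{2}}$.
The tuple $x$ is positive precisely when $Q(y_{2})>0$ or $y_{2}=0$. Let
$Z_{U}(y_{2}) \in CH^{1}(X_{U})$ be the class of $X_{U+\QQ y_{2}}$ in the first
case, and $-\omega$ in the second. Flat base change and the projection formula
give \[Z\big(x;(u',0)\big)=(-\omega)^{r-1-\dim U} \cdot
i_{U*}\big(P_{U}(u'x') \cdot Z_{U}(y_{2})\big).\] The contribution of $x'$ is
therefore $e_{x'+M^{r-1}}$ tensored with the image of
\begin{equation}
\sum_{y}Z_{U}(y_{2})\,\ee\big(Q(y)\tau+(y_{1},\zeta)\big)e_{y+M},\qquad
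\zeta=\sum_{i}z_{i}x_{i}', \label{Jac}
\end{equation}
under a linear map $CH^{1}(X_{U})\to\mathcal{P}_{r-1}$.

If $\dim U=n$ then this vanishes. Otherwise, consider the tensor product of the
theta function $\sum_{y_{1}}\ee\big(Q(y_{1})\tau+(y_{1},\zeta)\big)e_{y_{1}}$ of
$M_{1}$ with the series from Theorem \ref{Bor} for $M_{2}$. Since
$Q(\zeta)=N[z]$, it satisfies the law in (J), with weight $1+\frac{n}{2}$ and
representation $\rho_{M_{1} \oplus M_{2}}$. The series \eqref{Jac} is its image
under the standard intertwiner from $\rho_{M_{1} \oplus M_{2}}$ to $\rho_{M}$,
which takes $e_{y}$ to $e_{y+M}$ for $y \in M^{*}$ and to 0 otherwise. This
proves the proposition.
\end{proof}

\section{Polynomials on Lagrangian Subspaces \label{Lag}}

This section contains the algebraic part of the argument. Let $W=\QQ^{2r}$ be
the standard symplectic space of row vectors.

\begin{prop}
Let $s<r$, and let $G$ be a complex-valued function on the $s$-tuples of
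mutually orthogonal vectors in $W$. Assume that the restriction of $G$ to
$\Lambda^{s}$ is a polynomial of degree at most $m$ for every Lagrangian
$\Lambda \subseteq W$. Then $G$ is the restriction of a polynomial of degree at
most $m$ on $W^{s}$. \label{Gleason}
\end{prop}

No continuity is assumed. For $r=s=1$ the statement is false, since every
homogeneous function of degree $m$ on $\QQ^{2}$ satisfies the hypothesis.

\begin{proof}
Define $g:Sym_{r}(\QQ)\to\mathcal{P}_{r}$ by $g(S)(u)=G(uS,u)$. We first show
that $g$ is a polynomial map. Put $(\nabla_{R}g)(S)=g(S+R)-g(S)$. If $a$ is a
column vector with $ua=0$ then $u(S+taa^{\top})=uS$. Hence for $t\in\QQ$, every
value of $\nabla_{taa^{\top}}g$ vanishes on $K_{a}=\{u\,|\,ua=0\}$.

Choose rational matrices $u_{1},\ldots,u_{L}$ such that the evaluations at them
form a basis of the dual of $\mathcal{P}_{r}$. As $s<r$, there are non-zero
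vectors $a_{i}$ with $u_{i}a_{i}=0$. The basis property is preserved by small
perturbations of the $u_{i}$. Thus there are neighborhoods $O_{i}$ of $a_{i}$ in
$\RR^{r}$ such that, for any choice of $a_{i}' \in O_{i}$, no non-zero element
of $\mathcal{P}_{r}$ vanishes on all the $K_{a_{i}'}$. Since the difference
operators commute, we get
\begin{equation}
\nabla_{R_{1}}\cdots\nabla_{R_{L}}g=0 \label{diff}
\end{equation}
whenever each $R_{i}$ is a rational multiple of $aa^{\top}$ for some rational $a
\in O_{i}$. For each $i$ these matrices span $Sym_{r}(\QQ)$, and
$\nabla_{R+R'}$ is the sum of $\nabla_{R}$ and a translate of $\nabla_{R'}$.
Therefore Eq. \eqref{diff} holds for arbitrary $R_{i}$. It follows that $g$ is a
polynomial of degree less than $L$ on every lattice in $Sym_{r}(\QQ)$, hence on
the whole space.

By separating the homogeneous parts we may assume that $G$ is homogeneous, of
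degree $m'$ say. Let $\mathcal{S}$ be the tautological bundle on the complex
Lagrangian Grassmannian. We have shown that $\Lambda \mapsto G|_{\Lambda^{s}}$
agrees, at the rational points of the big cell, with a regular section of
$Sym^{m'}\big((\mathcal{S}^{*})^{\oplus s}\big)$. The same holds on every
translate of this cell by $Sp_{2r}(\QQ)$. These translates cover the
Grassmannian and the rational points are Zariski dense, so that the sections
glue to a global one.

Our bundle is a direct sum of Schur functors $\mathbb{S}_{\pi}(\mathcal{S}^{*})$,
and each non-zero summand is an irreducible homogeneous bundle. By the
Borel--Weil theorem its space of sections is an irreducible representation of
$Sp_{2r}(\CC)$. The restriction map from $\mathbb{S}_{\pi}(W_{\CC}^{*})$ to this
space is equivariant and non-zero, hence surjective. Our section thus comes from
$Sym^{m'}\big((W_{\CC}^{*})^{\oplus s}\big)$, which proves the proposition.
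\end{proof}

\section{An Uncertainty Principle for Jacobi Forms \label{Uncert}}

Let $F$ be partially modular of degree $r\geq2$, and put $j=r-1$. We show here
that a Jacobi form $F^{N}$ of large index is controlled by its first
coefficients, even after discarding those which lie in a thin strip.

\medskip

A positive definite $N$ of size $j$ has a unique expression
\[N[\xi]=\sum_{i=1}^{j}d_{i}\Big(\xi_{i}+\sum_{l>i}\nu_{il}\xi_{l}\Big)^{2}.\]
Put $\kappa=\kappa(N)=d_{j}$ and $\sigma(N)=\sum_{i}d_{i}$, so that
$N[\xi]\geq\kappa\xi_{j}^{2}$ and $\sigma(N)\leq\tr N$. We call $N$
\emph{reduced} if $|\nu_{il}|\leq\frac{1}{2}$ and $d_{i}\leq2d_{i+1}$ for all
the indices. The entries of a reduced $N$ are $O(\kappa)$.

Every rational $N>0$ is $GL_{j}(\ZZ)$-equivalent to a reduced $N'$ with
$\sigma(N')\leq\sigma(N)$. Indeed, the algorithm of \cite{LLL} alternates
between making $|\nu_{il}|\leq\frac{1}{2}$, which does not affect the $d_{i}$,
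and interchanging two adjacent basis vectors for which $d_{i}>2d_{i+1}$. The
latter step replaces $d_{i}$ by a number between $d_{i+1}$ and
$\frac{3}{4}d_{i}$ and preserves $d_{i}d_{i+1}$, so that it does not increase
$\sigma$.

For $T=\binom{N\ \ b}{b^{\top}\ t}$ we put $\alpha=N^{-1}b$ and
$t_{0}=t-N[\alpha]=\frac{\det T}{\det N}$. Then
\begin{equation}
T[(\xi,x)]=N[\xi+x\alpha]+t_{0}x^{2},\qquad\xi\in\RR^{j},\ x\in\RR.
\label{square}
\end{equation}
Write $a(T)$ for the polynomial $u' \mapsto F_{T}(u',0)$. The norm of an
$E$-valued polynomial will be the maximum of its norm over the matrices whose
entries have absolute value at most 1. For $\lambda$ and $\mu$ in $\RR^{j}$ set
\[g_{\lambda,\mu}(\tau)=\ee\big(N[\lambda]\tau\big)F^{N}(\tau,\lambda\tau+\mu)
=\sum_{b,t}a(T)\,\ee\big(T[(\lambda,1)]\tau+2b^{\top}\mu\big).\] By (S), the
norm $\|g_{\lambda,\mu}(\tau)\|$ depends only on $\lambda$ and $\mu$ modulo
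$\ZZ^{j}$. By (J),
\begin{equation}
\|g_{\lambda,\mu}(\gamma\tau)\|=|c\tau+d|^{k}\|g_{(\lambda,\mu)\gamma}(\tau)\|,
\qquad\gamma=\tbinom{*\ *}{c\ d} \in SL_{2}(\ZZ). \label{ginv}
\end{equation}

Let $R(N)$ be the maximum of $\|g_{\lambda,\mu}(\tau)\|$ over all $\lambda$ and
$\mu$ and over $\Im\tau=\frac{1}{2}$. Each $g_{\lambda,\mu}$ is bounded for
$\Im\tau\geq\frac{1}{2}$, since its exponents are non-negative. By the maximum
principle its norm is at most $R(N)$ there. Eq. \eqref{ginv} then bounds it by
$\varepsilon^{-k}R(N)$ for $\Im\tau=\varepsilon\leq\frac{1}{2}$. Taking
$\lambda=-\alpha$ and integrating over $\mu$ and $\Re\tau$ yields
\begin{equation}
\|a(T)\|\leq\varepsilon^{-k}e^{2\pi\varepsilon t_{0}}R(N),\qquad
0<\varepsilon\leq\tfrac{1}{2}. \label{coefbd}
\end{equation}
In the opposite direction we have the following

\begin{prop}
For every $\eta>0$ there is $\delta_{0}>0$ with the following property. Let
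$0<\delta\leq\delta_{0}$ and $0<\theta\leq\delta^{2}$. If $N$ is reduced and
$\kappa$ is large enough, then $R(N) \leq e^{\eta\kappa}\beta$, where $\beta$ is
the supremum of $\|a(T)\|$ over those $T$ with upper left block $N$ for which
\[t_{0}\leq\theta\kappa\qquad\text{and}\qquad\dist(\alpha_{j},\ZZ)\geq\delta.\]
\label{uncert}
\end{prop}

\begin{proof}
Write $R=R(N)$. Let $K\geq1$ and $y_{1}\geq2$ be parameters, assume that $\kappa
\geq K$, and put $p=\frac{K}{\kappa}\leq1$. We estimate
\[I(\tau)=\int_{(\RR/\ZZ)^{2j}}\|g_{\lambda,\mu}(\tau)\|^{p}\,d\lambda\,d\mu\]
from below at one point and from above on the line $\Im\tau=y_{1}$, and then
compare the two estimates.

Let the maximum $R$ be attained at $(\tau_{0},\lambda_{0},\mu_{0})$. The
function \[f(z)=\ee\big(N[\lambda_{0}]\tau_{0}+2\lambda_{0}^{\top}Nz\big)
F^{N}(\tau_{0},\lambda_{0}\tau_{0}+\mu_{0}+z)\] is holomorphic on $\CC^{j}$. We
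have $\|f(0)\|=R$, and
$\|g_{\lambda_{0}+\lambda,\mu_{0}+\mu}(\tau_{0})\|=e^{-\pi N[\lambda]}\|f(z)\|$
for $z=\lambda\tau_{0}+\mu$. The ball $|z|\leq\frac{1}{10\sqrt{K}}$ injects into
$\CC^{j}/(\ZZ^{j}\tau_{0}+\ZZ^{j})$, and on it $pN[\lambda]$ is bounded in terms
of $j$ alone, because $N$ is reduced. The mean value inequality for the
plurisubharmonic function $\|f\|^{p}$ thus gives
\begin{equation}
I(\tau_{0}) \geq c_{1}K^{-j}R^{p}, \label{lower}
\end{equation}
where $0<c_{1}\leq1$ depends only on $j$.

Now let $\Im\tau=y_{1}$. The points with $\dist(\lambda_{j},\ZZ)<2\delta$
contribute at most $4\delta R^{p}$ to $I(\tau)$. Take any other $\lambda$. If
$T[(\lambda,1)]\leq\theta\kappa$ then Eq. \eqref{square} gives
$t_{0}\leq\theta\kappa$ and $|\lambda_{j}+\alpha_{j}|\leq\delta$, so that
$\|a(T)\|\leq\beta$. For the remaining $T$ we apply Eq. \eqref{coefbd} with
$\varepsilon=\frac{1}{2}$. As $t_{0} \leq T[(\lambda,1)]$, the corresponding
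term of $g_{\lambda,\mu}(\tau)$ has norm at most
$2^{k}Re^{-y_{1}\theta\kappa}e^{-T[(\lambda,1)]}$. Moreover,
$T[(\lambda,1)]=N^{-1}[b+N\lambda]+t_{0}$ and the eigenvalues of $N$ are
$O(\kappa)$, whence $\sum_{b,t}e^{-T[(\lambda,1)]}=O(\kappa^{j})$ uniformly in
$\lambda$. Therefore $\|g_{\lambda,\mu}(\tau)\| \leq
c_{2}\kappa^{j}(\beta+Re^{-y_{1}\theta\kappa})$ with $c_{2}$ independent of $N$,
and
\begin{equation}
I(\tau)\leq4\delta R^{p}+(c_{2}\kappa^{j})^{p}\big(\beta^{p}+e^{-y_{1}\theta
K}R^{p}\big),\qquad\Im\tau=y_{1}. \label{upper}
\end{equation}

Let $\Delta$ be the discriminant function. By Eq. \eqref{ginv}, the continuous
function $I|\Delta|^{-kp/12}$ is invariant under $SL_{2}(\ZZ)$. It is
subharmonic, being the integral of $\|g_{\lambda,\mu}\Delta^{-k/12}\|^{p}$. The
set of those $\tau$ all of whose images under $SL_{2}(\ZZ)$ have imaginary part
at most $y_{1}$ is compact modulo this group, and it contains $\tau_{0}$. The
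maximum over this set is attained on its boundary. Hence $I(\tau_{0}) \leq
c_{3}^{p}\max_{\Im\tau=y_{1}}I(\tau)$, where $c_{3}$ depends only on $k$ and
$y_{1}$.

For fixed $K$ and $y_{1}$, both $c_{3}^{p}$ and $(c_{2}\kappa^{j})^{p}$ tend to
1 as $\kappa\to\infty$. For large $\kappa$, Eqs. \eqref{lower} and \eqref{upper}
thus yield \[c_{1}K^{-j}R^{p}\leq8\delta R^{p}+2e^{-y_{1}\theta
K}R^{p}+2\beta^{p}.\] Choose $K$ so that $4K^{j}/c_{1} \leq e^{\eta K}$, and put
$\delta_{0}=c_{1}K^{-j}/32$. Given $\delta$ and $\theta$, choose $y_{1}$ so that
$2e^{-y_{1}\theta K} \leq c_{1}K^{-j}/4$. Then $R^{p} \leq e^{\eta K}\beta^{p}$,
which is the assertion.
\end{proof}

\section{Convergence of Partially Modular Series \label{Conv}}

The coefficients appearing in Proposition \ref{uncert} can be recovered, by
interpolation, from Jacobi forms of smaller index. We now use this to bound all
the coefficients of a partially modular series $F$. In this section $C$ denotes
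constants which may depend on $F$ and $\varepsilon$, but not on $N$ or $T$.

\medskip

We shall use the following remark twice. Let $N$ and $N'=h_{1}Nh_{1}^{\top}$ be
positive definite indices, with $h_{1} \in GL_{j}(\ZZ)$, whose entries are
bounded by some $L\geq2$. As the denominators are bounded, the eigenvalues of
$N$ and $N'$ are at least $L^{-C}$. Hence the entries of $h_{1}^{\pm1}$ are at
most $L^{C}$ in absolute value. The action of $\diag(h_{1},1)$ on $T$ preserves
$t_{0}$, and by Eq. \eqref{sym} it changes $\|a(T)\|$ by a factor of at most
$L^{C}$.

\begin{lem}
If $r\geq2$ and $\varepsilon>0$ then $R(N) \leq Ce^{\varepsilon\sigma(N)}$ for
all reduced $N$. \label{induct}
\end{lem}

\begin{proof}
Put $\eta=\frac{\varepsilon}{8}$, and take $\delta\leq\delta_{0}$ with
$\pi\delta^{2}\leq\frac{\varepsilon}{8}$. Fix $m+2$ primes which are larger than
$\frac{1}{\delta}$, and take $\theta>0$ such that $\theta x^{2}\leq\frac{1}{4}$
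for each of these primes $x$. Let $N$ be reduced with large $\kappa$, and let
$T$ be one of the indices defining $\beta$ in Proposition \ref{uncert}. By Eq.
\eqref{sym} we may translate $\alpha$ by $\ZZ^{j}$ without changing $t_{0}$ or
$\|a(T)\|$. We thus assume that $|\alpha_{i}|\leq\frac{1}{2}$ for all $i$. Then
$|\alpha_{j}|\geq\delta$, and the entries of $T$ are $O(\kappa)$.

For each of our primes $x$ let $y$ be an integer nearest to $-x\alpha_{j}$. Then
$0<|y|<x$, so that the vectors $(y,x)$ are primitive and no two of them are
proportional. At most one of them satisfies $y+x\alpha_{j}=0$, and we keep $m+1$
of the others. Complete each of these to a matrix $h_{0} \in SL_{2}(\ZZ)$ with
first row $(y,x)$, taken from a finite set which is independent of $T$. Put
$h=\diag(1_{r-2},h_{0})$ and $T'=hTh^{\top}$, and let $N'$ and $t_{0}'$ be
associated with $T'$.

The numbers $d_{i}$ with $i<j$ are the same for $N'$ and for $N$, while by Eq.
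\eqref{square} the last one becomes
\[\kappa'=\kappa(y+x\alpha_{j})^{2}+t_{0}x^{2},\qquad\text{so that }
0<\kappa'\leq\tfrac{\kappa}{2}.\] The equality $\det T'=\det T$ reads
$t_{0}'\kappa'=t_{0}\kappa$, whence
$t_{0}'\leq\kappa/x^{2}\leq\delta^{2}\kappa$. Let $R'$ be the maximum of
$R(N'')$ over the reduced $N''$ with $\sigma(N'')\leq\sigma(N)-\frac{\kappa}{2}$.
The matrix $N'$ is equivalent to one of these. The remark above and Eq.
\eqref{coefbd}, with the parameter $\frac{1}{2}$, now give
\begin{equation}
\|a(T')\| \leq C\kappa^{C}e^{\pi\delta^{2}\kappa}R'. \label{aT'}
\end{equation}

Let $u'=(u'',v)$ have entries of absolute value at most 1, with $v$ its last
column, and consider
\[\Psi(\xi_{1},\xi_{2})=F_{T}(u'',\xi_{1}v,\xi_{2}v).\] This is a polynomial of
degree at most $m$, and $\Psi(1,0)=a(T)(u')$. Since $(u'',\zeta
v,0)h=(u'',\zeta yv,\zeta xv)$, Eq. \eqref{sym} shows that $\|\Psi(\zeta y,\zeta
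x)\|\leq\|a(T')\|$ for $|\zeta|\leq1$. A polynomial of degree at most $m$ which
vanishes on $m+1$ distinct lines is zero, so that the maximum over these $m+1$
discs is a norm on such polynomials. Only finitely many configurations of discs
occur. Hence $\|a(T)\|$ also satisfies the bound \eqref{aT'}, with another
constant.

Proposition \ref{uncert} now yields $R(N) \leq
C\kappa^{C}e^{\varepsilon\kappa/4}R' \leq e^{\varepsilon\kappa/2}R'$ once
$\kappa$ is large enough. Only finitely many reduced indices have $\kappa$, or
$\sigma$, below a given bound. The lemma follows by induction on $\sigma(N)$.
\end{proof}

\begin{prop}
For every $r\geq1$ and $\varepsilon>0$ we have $\|a(T)\| \leq Ce^{\varepsilon\tr
T}$ for all $T$. If $s<r$ then the same bound holds for $\|F_{T}\|$, so that $F$
converges absolutely and locally uniformly on $\mathcal{H}_{r}$. \label{conv}
\end{prop}

\begin{proof}
We prove the first assertion by induction on $r$. For $r=1$ the $a(T)$ are the
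coefficients of a holomorphic modular form. Let $r\geq2$. If $N$ is positive
definite then we reduce it without increasing $\sigma$, at the cost of a factor
which is polynomial in $\tr T$. As $\sigma(N)$ and $t_{0}$ are at most $\tr T$,
the bound follows from Lemma \ref{induct} and Eq. \eqref{coefbd}, both applied
with a smaller $\varepsilon$.

If $N$ is singular then it has a primitive null vector whose size is polynomial
in $\tr T$. This vector is the first row of a matrix in $GL_{j}(\ZZ)$ of
polynomial size. We may thus assume that the first row of $N$ vanishes, and then
so does that of $T$. The terms of $F$ with this property form a partially
modular series of degree $r-1$, if we absorb the dependence on the first column
of $u$ by replacing $E$ with $E\otimes\mathcal{P}_{1}$, the action on the second
factor being trivial. The induction hypothesis applies to this series.

If $s<r$ then every rational $u$ has the form $(u',0)h$ with $h \in
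GL_{r}(\ZZ)$. As $\mathcal{P}_{r}$ has finite dimension, its elements are
determined by their restrictions to such matrices for $h$ in a fixed finite set.
By Eq. \eqref{sym}, $\|F_{T}\|$ is at most $C$ times the maximum of
$\|a(hTh^{\top})\|$ over this set. This proves the proposition.
\end{proof}

\section{Modularity of the Generating Series \label{Main}}

We now combine the previous sections, first for formal series and then for
special cycles.

\begin{thm}
Every partially modular series with $s<r$ is the Fourier expansion of a
quasimodular form. \label{formal}
\end{thm}

\begin{proof}
By Proposition \ref{conv} the series defines a holomorphic function $F$.
Condition (S) now holds for this function, and (J) says that
\begin{equation}
(F|\gamma_{1})\big(\Omega;(u',0)\big)=F\big(\Omega;(u',0)\big) \label{edge}
\end{equation}
for $\gamma_{1}$ in the last copy of $Mp_{2}(\ZZ)$.

Fix $\Omega$, and let $\Lambda_{0} \subseteq W$ be the Lagrangian of the vectors
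$(0,d)$. Every Lagrangian is $\Lambda=\Lambda_{0}\gamma$ for some $\gamma \in
Mp_{2r}(\ZZ)$, and we define an $E$-valued polynomial on $\Lambda^{s}$ by
\[G_{\Lambda}\big((0,u)\gamma\big)=(F|\gamma)(\Omega;u).\] By (S) it does not
depend on the choice of $\gamma$.

We claim that $G_{\Lambda}$ and $G_{\Lambda'}$ agree on
$(\Lambda\cap\Lambda')^{s}$. Assume first that $\Lambda\cap\Lambda'$ has
dimension $r-1$. Let $I_{0}\subseteq\Lambda_{0}$ be defined by the vanishing of
the last coordinate. We can choose $\gamma$ so that $\Lambda=\Lambda_{0}\gamma$
and $\Lambda\cap\Lambda'=I_{0}\gamma$. The Lagrangians containing $I_{0}$
correspond to the lines in the plane $I_{0}^{\perp}/I_{0}$, on which
$SL_{2}(\ZZ)$ is transitive. Hence $\Lambda'=\Lambda_{0}\gamma_{1}\gamma$ with
$\gamma_{1}$ as in Eq. \eqref{edge}. As $\gamma_{1}$ fixes $I_{0}$ pointwise,
the claim is obtained by applying $\gamma$ to that equation. In general, take
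$v\in\Lambda'\setminus\Lambda$. The Lagrangian $(\Lambda \cap v^{\perp})+\QQ v$
meets $\Lambda$ in dimension $r-1$, and it contains both $\Lambda\cap\Lambda'$
and $v$. The claim thus follows by induction on the codimension of
$\Lambda\cap\Lambda'$.

The $G_{\Lambda}$ therefore define one function on the tuples of mutually
orthogonal vectors in $W$. By Proposition \ref{Gleason} it comes from a
polynomial function $G(\Omega;c,d)$ of degree at most $m$ on $\mathcal{J}_{r}$.
This function is determined linearly by its values at finitely many rational
tuples, so that it is holomorphic in $\Omega$. Then Eq. \eqref{qm} holds with
$H(\Omega;c,w)=G(\Omega;c,w-c\Omega)$, and Lemma \ref{findim} gives the
condition on the Fourier expansion. This proves the theorem.
\end{proof}

Our main result is the following
\begin{thm}
Let $M$ be an even lattice of signature $(n,2)$ with $n\geq1$, and let $P$ be a
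coefficient system in $s$ vectors, of any degree and of codimension $q$, on a
smooth family $Y \to X$.
\begin{itemize}
\item[$(i)$] If $r>s$ then the coefficients of $\Theta_{P,r}$ span a
finite-dimensional subspace of $CH^{r+q}(Y)$, and $\Theta_{P,r}$ is a
quasimodular form of weight $1+\frac{n}{2}$ and representation $\rho_{M,r}$ with
values in this subspace.
\item[$(ii)$] If $r \geq s$ then the same assertions hold for
$\omega\cdot\Theta_{P,r}$ in $CH^{r+q+1}(Y)$, and this form is of theta type.
\end{itemize} \label{main}
\end{thm}

\begin{proof}
Let $r>s$, and let $\mathcal{Z}$ be the span of the coefficients. By Proposition
\ref{partial} and Theorem \ref{formal}, the map $\psi\mapsto\psi(\Theta_{P,r})$
embeds the dual of $\mathcal{Z}$ into a space of quasimodular forms. That space
has finite dimension by Lemma \ref{findim}, which gives $(i)$.

For $(ii)$ we apply $(i)$ in degree $r+1$. If $x \in V^{r+1}$ is positive and
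the last diagonal entry of $Q(x)$ vanishes, then $x_{r+1}=0$. Hence
$\Phi\Theta_{P,r+1}=-\omega\cdot\Theta_{P,r} \otimes e_{0}$. As $Mp_{2r}(\ZZ)$
acts trivially on the last factor $\CC[D_{M}]$, Lemma \ref{Phi} completes the
proof.
\end{proof}

For $m=0$, part $(i)$ is the theorem of \cite{Zh} and \cite{BR}. Two cases of
part $(ii)$ can be stated in classical terms.
\begin{cor}
$(i)$ If $s=1$ and $P$ is homogeneous of degree $m$ then
$\omega\cdot\Theta_{P,1}(\tau;1)$ is a quasimodular form of weight
$1+\frac{n}{2}+m$, depth at most $\frac{m}{2}$, and representation $\rho_{M}$.
$(ii)$ If $P$ is multilinear and alternating in its $s$ arguments then
$\omega\cdot\Theta_{P,r}$ is a holomorphic Siegel modular form of weight
$\det^{1+n/2}\otimes\bigwedge^{s}$ and representation $\rho_{M,r}$ for every $r
\geq s$. \label{classical}
\end{cor}

\begin{proof}
The first assertion is the example preceding Lemma \ref{findim}. In the second,
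replacing $u$ by $au$ with $a \in GL_{s}(\CC)$ multiplies the series by $\det
a$. By uniqueness the same holds for $H$. We can thus represent $H$ by a
polynomial in $w$ and the symmetric matrix $cw^{\top}$ which transforms by $\det
a$. Each of the $s$ row indices then occurs exactly once in each monomial, and
the polynomial is alternating in these indices. A monomial containing an entry
of $cw^{\top}$ is fixed by a transposition, so that it cannot occur. Hence $H$
does not depend on $c$.
\end{proof}

Theorem \ref{main} also provides theta lifts with values in Chow groups. Let
$s<r$, and let $H$ be associated with $\Theta_{P,r}$. By Eq. \eqref{Hlaw}, the
nearly holomorphic function
$\widehat{\Theta}(\Omega;w)=H\big(\Omega;w(\Omega-\overline{\Omega})^{-1},w\big)$
satisfies \[\widehat{\Theta}(\gamma\Omega;w)=\varphi(\Omega)^{n+2}
\rho_{M,r}(\gamma)\widehat{\Theta}\big(\Omega;w(C\Omega+D)\big),\] and it is
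bounded on Siegel sets. Its Petersson product with a holomorphic cusp form
having the same transformation law is therefore a well-defined element of
$CH^{r+q}(Y)$.

\section{Kuga--Satake Varieties and Further Generalizations \label{KS}}

We end with the coefficient systems which motivated our definition, and with the
questions that our method leaves open.

\medskip

After shrinking $\Gamma$ we may assume that it lifts isomorphically to a
subgroup of $Spin(V)$ which preserves the Clifford algebra $C(M)$ under left
multiplication. The Kuga--Satake construction then gives an abelian scheme
$\mathcal{A} \to X$ whose fibers have first homology $C(M)$. Left multiplication
by $y \in U \cap M$ is an endomorphism of $\mathcal{A}$ over $X_{U}$ (see
\cite{MP}). Let $\ell_{U}(y)$ be the pull-back of the class of the
Poincar\'{e} bundle on $\mathcal{A}\times\mathcal{A}^{\vee}$ over $X_{U}$ under
$y\times1$. It is additive in $y$, hence it extends linearly to $U$, and it is
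compatible with inclusions and with the action of $\Gamma$.

Let $Y$ be the $m$th fiber power of $\mathcal{A}\times_{X}\mathcal{A}^{\vee}$
over $X$. For any indices $i_{1},\ldots,i_{m}$ between 1 and $s$, the formula
\[P_{U}(y_{1},\ldots,y_{s})=pr_{1}^{*}\ell_{U}(y_{i_{1}}) \cdots
pr_{m}^{*}\ell_{U}(y_{i_{m}}) \in CH^{m}(Y_{U})\] defines a coefficient system,
and so does any linear combination of such expressions. On a fiber, the
cohomology class of this product is the tensor $y_{i_{1}}\otimes\ldots\otimes
y_{i_{m}}$. The cycles of \cite{FM} are thus obtained from the cohomology
classes of our $Z(x;u)$ by harmonic projection and a Young symmetrizer. The
highest weight vector for a diagram with $s$ rows involves $s$ vectors, and its
translates under $GL_{r}$ are accounted for by the variable $u$. Part $(i)$ of
Theorem \ref{main} therefore covers all the diagrams with fewer than $r$ rows,
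and part $(ii)$ covers every diagram.

For example, take $s=1$ and any $n$ and $m$. For every $r\geq2$ the classes
\[\sum_{x\in\Gamma\backslash(\mu+M^{r}),\
Q(x)=T}i_{U*}\big(pr_{1}^{*}\ell_{U}(x_{1}) \cdots
pr_{m}^{*}\ell_{U}(x_{1})\big),\qquad T>0,\ \mu \in D_{M}^{r},\] in which $U$ is
the span of $x$, lie in a subspace of finite dimension of $CH^{r+m}(Y)$. When
$n=3$ and $r=2$ they lie over the modular and Shimura curves in a Siegel
threefold, or in an inner form of it.

\medskip

Two questions remain. The first is whether $\Theta_{P,r}$ itself is quasimodular
when $s=r$. For $r=1$ this is the problem of \cite{Z2} in arbitrary dimension.
Theorem \ref{formal} cannot extend to this case, since for $r=s=1$ condition (J)
says nothing about the terms of positive degree in $u$. The second question is
whether the form in part $(i)$ of Theorem \ref{main} is of theta type before the
multiplication by $\omega$. By part $(ii)$, both answers are positive whenever
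this multiplication is injective on the span of the cycles.

Proposition \ref{Gleason} is a statement of linear algebra, and Proposition
\ref{uncert} rests on the maximum principle rather than on the structure of
rings of modular forms. We therefore expect the method to extend to totally real
fields and to unitary groups, where it would bear on the modularity assumed in
\cite{L}. We have not carried out this extension.

\end{document}
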